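\documentclass[12pt,a4paper,centertags]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\T}{\mathcal{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\par\smallskip\noindent\underline{\emph{Step #1}.}}

\begin{document}
\title[Isolated singularities for the stochastic NSeqs]{Isolated singularities for a 3D stochastic Navier-Stokes equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
The 3D Navier-Stokes equation on the torus is studied under a non degenerate additive noise with a power law spectrum. Almost surely, a regular solution can blow up at one point only, and no solution of finite energy develops two new singularities at the same time. For a range of power laws, the solutions obtained by vanishing hyperviscosity have at most two singular points at every time. The Caffarelli-Kohn-Nirenberg theorem and its stochastic version allow uncountably many.
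\end{abstract}
\maketitle

\section{Introduction}
Does a non degenerate additive noise make the 3D Navier-Stokes equations more regular? For the laws of solutions the answer is positive. Da Prato \& Debussche \cite{DD} constructed a strong Feller transition semigroup. Flandoli \& Romito \cite{FR07,FR08} showed that every Markov selection is strong Feller, and that the transition probabilities of all selections are equivalent. The aim behind these works, well posedness for regular data, is still open.

Much less is known about the paths. By Caffarelli, Kohn \& Nirenberg \cite{CKN}, the singular set of a deterministic suitable weak solution has one-dimensional Hausdorff measure zero. Flandoli \& Romito \cite{FR02} proved the same with noise, and showed that a stationary solution has almost surely no singular point at a given time. Agresti \cite{Ag1} bounds the dimension of the singular times for more general noises. To our knowledge, no result says that additive noise improves the singular set at the random times when it is not empty. This paper proves such a result.

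On the torus $\T=(\R/2\pi\mathbb{Z})^3$ we consider
\begin{equation}\label{e:NS}
\partial_t u+(u\cdot\nabla)u+\nabla p=\nu\Delta u+\sum_{i=1}^\infty\sigma_ih_i(x)\dot\beta_i(t),
\qquad \Div u=0.
\end{equation}
The $\beta_i$ are independent Brownian motions, the $h_i$ are the eigenfunctions of the Stokes operator, with eigenvalues $\lambda_i$, and
\[
\sigma_i^2=\lambda_i^{-\alpha},\qquad \alpha>\tfrac32 .
\]
The viscosity $\nu>0$ is arbitrary. The equation of \cite{FR07} is the case $\alpha=3$.

Our first result (Theorem \ref{t:one}) holds for all $\alpha>\frac32$: \emph{almost surely, if the regular solution blows up, it does so at exactly one point}. More generally, call a singular point primary if the solution is regular near it at all slightly earlier times. For every martingale solution, Markov or not, no two primary points are simultaneous. Moreover, either blow-up never occurs, or its time and place have a law equivalent to the Lebesgue measure (Theorem \ref{t:density}).

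The second result (Theorem \ref{t:two}) concerns all singular points and holds for $\frac32<\alpha<\frac52$. Every limit of the hyperviscous approximations of Lions has almost surely \emph{at most two singular points at every time}. The times with two singular points form a set of Hausdorff dimension zero.

Without noise, finiteness of the number of singular points is known under additional scale invariant bounds (Seregin \cite{Se}, Choe, Wolf \& Yang \cite{CWY}). The deterministic analogues of our statements are false unless blow-up is impossible. Indeed, if $u$ blows up, then $m\,u(m^2t,mx)$ blows up at $m^3$ points at once. Transport noise can prevent blow-up with high probability (Flandoli \& Luo \cite{FL}, Agresti \cite{Ag2}), but that is a different equation and a different mechanism. A deterministic relative of our first result is the genericity of one-point blow-up for the one-dimensional semilinear heat equation, due to Herrero \& Vel\'azquez \cite{HV}.

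The proofs use no stability property of blow-up. We enclose a singularity in a ball whose boundary is regular. We then extend the solution \emph{exactly} from this ball to a solution on the torus which is bounded elsewhere, and whose noise has been resampled outside the ball. The price is an adapted smooth force, which Girsanov's theorem absorbs. This is the main construction of the paper. It uses a rapidly convergent iteration with smoothing, in the spirit of Nash \cite{Na}. Two simultaneous singularities would thus give two regular solutions, driven by imperfectly correlated noises, with the same blow-up time. Hypercontractivity (Nelson \cite{Nel}) excludes this. The idea of separating correlated copies of a diffuse random variable in this way comes from Tsirelson \cite{Ts}, and we use the martingale proof of hypercontractivity due to Neveu \cite{Nev}.

We do not prove well posedness or uniqueness of Markov selections. Blow-up at a single point remains possible.

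\section{Preliminaries}
\subsection{Notations}
Let $H$ be the space of square integrable divergence free fields on $\T$ with zero mean, $\Pi$ the orthogonal projection onto $H$, and $A=-\Delta$. Let $E$ be the space of continuous fields in $H$, with the supremum norm. Set $\HH=D(A^{\alpha/2})$, with norm $\|\cdot\|$. The embedding $\HH\subset H$ is Hilbert-Schmidt, and $W=\sum_i\sigma_ih_i\beta_i$ is a cylindrical Wiener process on $\HH$. Any such process, relative to the given filtration, will be called a \emph{noise}. Filtrations satisfy the usual conditions. We freely enlarge the probability space by independent noises, and in particular we extend $W$ to negative times.

We write $Q_r(t,x)=(t-r^2,t)\times B(x,r)$. If $f$ is smooth and divergence free in a ball of centre $y$, then $f=\curl\mathcal{P}_yf$ there, where
\[
\mathcal{P}_yf(x)=\int_0^1 a\,f(y+a(x-y))\times(x-y)\,da .
\]

For $\eps\in[0,1]$ let $L_\eps=\partial_t-\nu\Delta+\eps\Delta^2$ and $S_\eps(t)=\mathrm{e}^{t(\nu\Delta-\eps\Delta^2)}$, and consider
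\begin{equation}\label{e:eq}
L_\eps u+\Pi\Div(u\otimes u)=\partial_tW .
\end{equation}
Equation \eqref{e:NS} is the case $\eps=0$. Positive $\eps$ is needed only for Section \ref{s:two}. No constant below depends on $\eps$.

Let $k_\eps(t,\cdot)$ be the kernel of $S_\eps(t)$ on $\R^3$, and let $G_\eps(t,\cdot)=k_\eps(t,\cdot)*\frac1{4\pi|x|}$. Since $\curl\curl=-\Delta\Pi$, the kernel $K_\eps$ of $S_\eps(t)\Pi\Div$ is made of third derivatives of $G_\eps$. All kernels are set to zero for $t\le0$. Put $\ell=t^{1/2}+(\eps t)^{1/4}$. The Fourier transform shows that the functions $\ell^3k_\eps(t,\ell\,\cdot)$ form a bounded subset of the Schwartz space. Therefore
\begin{equation}\label{e:kernel}
\begin{gathered}
|\nabla^jk_\eps|\le\frac{C_j}{(|x|+\ell)^{3+j}},\qquad
|\nabla^jG_\eps|\le\frac{C_j}{(|x|+\ell)^{1+j}},\\
\|k_\eps(t)\|_{L^q}\le C\ell^{-3+3/q},\qquad
\|K_\eps(t)\|_{L^q}\le C\ell^{-4+3/q}.
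\end{gathered}
\end{equation}
In particular $K_\eps$ is locally in $L^q$ of space-time for $q<\frac54$. By periodisation, $S_\eps(t)\Pi\Div$ has norm at most $Ct^{-1/2}$ on $L^1(\T)$ and on $L^\infty(\T)$, and its kernel is bounded away from $x=0$.

We also need an interior estimate. Suppose $L_\eps f=F$ in a cylinder $Q$, and let $Q'$ be obtained by shrinking the ball and raising the bottom of $Q$. Then
\begin{equation}\label{e:interior}
\|\nabla^jf\|_{L^\infty(Q')}\le C\bigl(\|f\|_{L^1(Q)}+\|F\|_{L^1_tC^j_x(Q)}\bigr).
\end{equation}
To see this, apply Duhamel's formula to $f$ times a cut-off function. In the commutator terms move all derivatives onto $k_\eps$, which is then evaluated away from the origin.

\subsection{Definitions, assumptions and known results}
Let $z_\eps(t)=\int_0^tS_\eps(t-t')\,dW_{t'}$. Since $\sum\sigma_i^2<\infty$, we have $z_\eps\in L^2_{\rm loc}H^1$ and
\[
\EE|z_\eps(t,x)-z_\eps(t',x')|^2\le C(|t-t'|+|x-x'|^2).
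\]
By Kolmogorov's criterion these Gaussian fields are continuous and tight. On bounded time intervals $\EE\sup|z_\eps|^2$ is bounded uniformly in $\eps$.

\begin{definition}
A \emph{solution} is an adapted process $u$, defined on $[0,\zeta)$ for a stopping time $\zeta\in(0,\infty]$ and weakly continuous in $H$, which satisfies \eqref{e:eq} with $\eps=0$ in the sense of distributions, and is such that almost surely
\[
\sup_{t<\zeta\wedge m}\|u(t)\|_{L^2}^2+\int_0^{\zeta\wedge m}\|\nabla u\|_{L^2}^2\,dt<\infty\qquad\text{for all }m .
\]
\end{definition}

No energy inequality is required. Every solution of the martingale problem of \cite{FR07} is a solution with $\zeta=\infty$.

\begin{definition}
A point $(t,x)$ with $0<t\le\zeta$, $t<\infty$, is \emph{singular} if $u$ is essentially unbounded in each of its neighbourhoods. It is \emph{primary} if $u$ is unbounded on $Q_r(t,x)$ for all small $r$ and, for some $\varrho>0$,
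\begin{equation}\label{e:before}
u\text{ is bounded on }[t-\varrho,t']\times B(x,\varrho)\text{ for every }t'<t .
\end{equation}
\end{definition}

Given $x_0\in E$, the contraction principle gives a maximal solution in $C([0,T);E)$ of
\begin{equation}\label{e:mild}
u(t)=S_\eps(t)x_0+z_\eps(t)-\int_0^tS_\eps(t-t')\Pi\Div(u\otimes u)\,dt' .
\end{equation}
We call it the \emph{regular solution}. It is unique among bounded solutions, it is a Borel function of the path of $W$, and it is unbounded near $T$ if $T<\infty$. The field $v=u-z_\eps$ satisfies
\[
\frac{d}{dt}\|v\|_{L^2}^2+\nu\|\nabla v\|_{L^2}^2\le C\|z_\eps\|_{L^\infty}^2\|u\|_{L^2}^2 .
\]
Hence for $\eps=0$ the regular solution is a solution with $\zeta=T$. If $T<\infty$, it has at least one singular point at time $T$, by compactness, and all such points are primary. We call them \emph{blow-up points}.

For $\eps>0$ the kernel $K_\eps$ is locally in $L^1_tL^q_x$ for every $q<\infty$. So \eqref{e:mild} turns the bound in $L^2$ into a bound in $L^4$, and then in $L^\infty$. Thus $T=\infty$. Similarly, for $x_0\in H$ the unique finite energy solution $u_\eps$ (Lions \cite{Li}) is continuous in $(t,x)$ for $t>0$. By It\^o's formula,
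\begin{equation}\label{e:energy}
\EE\Bigl[\sup_{t\le m}\|u_\eps\|_{L^2}^2+\int_0^m\|\nabla u_\eps\|_{L^2}^2\,dt\Bigr]\le C(m,x_0).
\end{equation}
By the usual compactness method (Flandoli \& Gatarek \cite{FG}), the laws of $u_\eps$ are tight in $L^2_{\rm loc}([0,\infty);H)$. Every limit as $\eps\to0$ is the law of a solution with $\zeta=\infty$ starting at $x_0$. We call it a \emph{hyperviscous limit}.

Finally, if $\nabla u$ is locally square integrable, set
\[
\mathcal{N}(u)=\Bigl\{(t,x):\ \limsup_{r\to0}\frac1r\int_{Q_r(t,x)}|\nabla u|^2>0\Bigr\}.
\]
By the covering argument of \cite[Section 6]{CKN}, this set has one-dimensional Hausdorff measure zero. The next proposition is a version of the criteria of \cite{CKN,FR02}. We need it backward in time and uniformly in $\eps$, so it is proved in the appendix.

\begin{proposition}\label{p:ckn}
\emph{(i)} Let $u$ be a path of a solution, and assume \eqref{e:before}. If $(t,x)\notin\mathcal{N}(u)$, then $u$ is bounded on some $Q_r(t,x)$.

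\emph{(ii)} Let $u_n$ be paths of solutions of \eqref{e:eq} with $\eps_n\downarrow0$, and $z_n$ the corresponding stochastic convolutions. Assume that, on bounded time intervals, $z_n$ is uniformly bounded, $u_n$ is bounded in $L^\infty L^2\cap L^2H^1$, and $u_n\to u$ in $L^2$. Then every point with $t>0$ outside $\mathcal{N}(u)$ has a neighbourhood on which the $u_n$ are uniformly bounded.
\end{proposition}

\section{Blow-up at a single point}
\begin{theorem}\label{t:one}
Let $\alpha>\frac32$ and let $u$ be a solution. Almost surely, $u$ has at most countably many primary points, and no two of them have the same time coordinate.

In particular, for every $x_0\in E$, almost surely on $\{T<\infty\}$ the regular solution of \eqref{e:NS} has exactly one blow-up point $(T,X)$.
\end{theorem}

\begin{theorem}\label{t:density}
Let $m_{x_0}(N)=\PP[T<\infty,\ (T,X)\in N]$. One of the following holds.
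\begin{enumerate}
\item All the measures $m_{x_0}$ vanish, and every solution has almost surely no primary point.
\item Every $m_{x_0}$ is equivalent to the Lebesgue measure on $(0,\infty)\times\T$.
\end{enumerate}
\end{theorem}

That the possibility of blow-up does not depend on the initial condition was found in \cite{FR08}, by means of the strong Feller property.

We first derive both theorems from two tools, which are proved in the subsections below. A \emph{box} is a quadruple $(s,y,r,\delta)$ with rational entries, where $s>0$, $y\in\T$, $0<\delta<r$ and $r+4\delta<1$. Given a box, write $B_j=B(y,r+j\delta)$. Its \emph{core} is $(s+3\delta,\infty)\times B_0$ and its \emph{shell} is
\[
\Sigma=\bigl([s,s+3\delta]\times B_4\bigr)\cup\bigl([s,\infty)\times(B_4\setminus B_{-1})\bigr).
\]

\begin{proof}[Proof of Theorem \ref{t:one}]
\step{1} Say that a box \emph{captures} a primary point $(t,x)$ if the point is in the core, $u$ is bounded on the part of $\Sigma$ before time $t$, and $u$ is bounded on $[s,t']\times B_4$ for every $t'<t$.

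Every primary point is captured by boxes with $B_4$ arbitrarily small and $s$ arbitrarily close to $t$. Indeed, the distances from $x$ of the points of $\mathcal{N}(u)$ at time $t$ form a null set. So there are arbitrarily small spheres around $x$ which miss $\mathcal{N}(u)$ at time $t$. By Proposition \ref{p:ckn}(i), compactness and \eqref{e:before}, $u$ is bounded near such a sphere during $[t-\varrho,t)$. It remains to choose $y,r$ close to its centre and radius, then $s$, and then $\delta$ small.

All the points captured by one box have the same time. Thus countability will follow from the rest of the theorem.

\step{2} Fix a box, a time $s_0\le s$, a datum $x_0\in E$ and an integer $M$. Let $W'$ be a noise on $[s_0,\infty)$ whose increments after time $s$ agree on $B_4$ with those of $W$. Let $\tau$ be the first time at which one of the bounds \eqref{e:bounds} below fails, truncated at $(\zeta\vee s_0)\wedge(s_0+M)$. Proposition \ref{p:local} gives a force $g_M$ and a field $\tilde u$.

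Suppose that the box captures $(t,x)$. Then $\tau\ge t$ for $M$ large. The field $\tilde u$ is bounded up to every time $t'<t$, and it is unbounded near $(t,x)$. By uniqueness of bounded solutions, we obtain:
\begin{equation}\label{e:capture}
\parbox{0.84\textwidth}{for $M$ large, the regular solution started from $x_0$ at time $s_0$ and driven by $W'+\int g_M\,dt$ has the blow-up point $(t,x)$.}
\end{equation}

\step{3} Let $N$ and its translate $N+(h,a)$ be Borel subsets of $(0,\infty)\times\T$. We claim:
\begin{equation}\label{e:transfer}
\parbox{0.84\textwidth}{if the regular solution from $x_0$ has a.s.\ no blow-up point in $N+(h,a)$, then every solution has a.s.\ no primary point in $N$.}
\end{equation}
The law of the noise is invariant under space translations. Translating the solution, we may therefore assume $a=0$. Take $s_0=-h$ and $W'=W$. A primary point $(t,x)\in N$ has $t>s_0$, so it is captured by a box with $s\ge s_0$. By \eqref{e:capture}, one of countably many regular solutions from $x_0$ blows up at $x$ after a time $t+h$. By Girsanov's theorem, each of them is driven by a process whose law is equivalent to that of a noise. This proves \eqref{e:transfer}.

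It follows that $T$ has no finite atom. Indeed, apply \eqref{e:transfer} to the regular solution and $N=\{t\}\times\T$. If $\PP[T=t]>0$, then $\PP[T=t+h]>0$ for all $h>0$, which is absurd.

\step{4} Fix two boxes whose balls $B_4$, denoted by $O_1$ and $O_2$, have disjoint closures. By Lemma \ref{l:proj}(i) and \eqref{e:resample} below, there are noises $W^1,W^2$ with correlation at most some $\rho<1$, such that $W^i=W$ on $O_i$. Apply Step 2 to the $i$-th box with $W'=W^i$, $s_0=0$ and $x_0=0$. Let $T^i_M$ be the blow-up time of the resulting regular solution, and $T$ that of the regular solution from $0$.

Choose $p\in(1+\rho,2)$ and divide a bounded time interval $I_0$ into small intervals $I$. By Proposition \ref{p:hyper},
\[
\PP[T^1_M=T^2_M\in I_0]\le C\sum_I\PP[T\in I]^{2/p}\le C\max_I\PP[T\in I]^{2/p-1}.
\]
By Step 3 the right hand side tends to zero with the mesh. So almost surely $T^1_M$ and $T^2_M$ never take the same finite value, for any $M$ and any such pair of boxes. By Step 1 and \eqref{e:capture}, two simultaneous primary points would contradict this.
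\end{proof}

\begin{proof}[Proof of Theorem \ref{t:density}]
Let $N$ be Lebesgue null. By Fubini's theorem $m_0(N+(h,a))=0$ for almost all $h>0$ and $a\in\T$. Hence $m_{x_0}(N)=0$ for all $x_0$, by \eqref{e:transfer}.

Assume now that $m_{x_0}(N)=0$ for some $x_0$ and some $N$ of Lebesgue measure $|N|\in(0,\infty)$. By \eqref{e:transfer}, $m_{x_1}(N-(h,a))=0$ for all $x_1\in E$ and all $(h,a)\in\R\times\T$. Integration in $(h,a)$ gives $|N|\,m_{x_1}((0,\infty)\times\T)=0$. So all the measures vanish, and \eqref{e:transfer} gives the rest of the first alternative.
\end{proof}

\subsection{Exact localisation}
A cut-off of the solution leaves an error far too rough to belong to $\HH$. The next lemma makes the error smooth, without changing the solution away from the support of the error.

\begin{lemma}\label{l:correct}
Let $F\subset[s_0,\infty)\times\T$ be closed, and let $F_\delta$ be its open $\delta$-neighbourhood. Let $U$ be a vector field and $R$ a matrix field on $[s_0,\tau)\times\T$. Assume that $|U|\le M$ on $F_\delta$, $|R|\le M$, and $R=0$ outside $F$. Then there are $H$-valued fields $w$ and $g$ on $[s_0,\tau)$ such that
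\begin{equation}\label{e:correct}
L_\eps w+\Pi\Div(U\otimes w+w\otimes U+w\otimes w+R)=g,\qquad w(s_0)=0 .
\end{equation}
Moreover $|w|\le1$, $w=0$ outside $F_\delta$, and $\sup_t\|g(t)\|_{H^j}\le C(j,\delta,M)$ for every $j$. The values of $w$ and $g$ at time $t$ are measurable functions of $U$ and $R$ up to time $t$.
\end{lemma}
\begin{proof}
\step{1} Let $\phi$ be smooth on $\R\times\R^3$, equal to $1$ near the origin, and supported in $\{|t|\le1,\ |x|\le1\}$. For $N\ge1$ put $\phi_N=\phi(N^2t,Nx)$ and $\Gamma_N=\phi_NG_\eps$. By \eqref{e:kernel}, $\|\nabla^3\Gamma_N\|_{L^1(\R\times\R^3)}\le C/N$. Furthermore
\[
L_\eps\Gamma_N=\delta_0(t)\frac{\phi(0,Nx)}{4\pi|x|}+[L_\eps,\phi_N]G_\eps .
\]
The commutator contains only space derivatives of $G_\eps$, and it is supported where $|x|+\sqrt t$ is comparable to $1/N$. Hence $-\Delta L_\eps\Gamma_N=\delta_{(0,0)}+E_N$, where $\nabla^jE_N$ is a measure on $\{t\ge0\}$ of total variation at most $C_jN^{j+2}$.

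For a bounded matrix field $R$, extended by zero before $s_0$, define by space-time convolution
\[
\mathcal{G}_NR=-\curl\curl\Div(\Gamma_N*R),\qquad
\mathcal{E}_NR=-\Pi\Div(E_N*R).
\]
Both operators use only the past and take values in $H$. Since $\curl\curl=-\Delta\Pi$,
\begin{equation}\label{e:param}
L_\eps\mathcal{G}_NR+\Pi\Div R=\mathcal{E}_NR .
\end{equation}
We also have
\[
\|\mathcal{G}_NR\|_{L^\infty}\le CN^{-1}\|R\|_{L^\infty},\qquad
\sup_t\|\mathcal{E}_NR\|_{H^j}\le C_jN^{j+3}\|R\|_{L^\infty},
\]
and $\mathcal{G}_NR$ is supported within distance $2/N$ of the support of $R$.

\step{2} Let $N_n=2^nN_0$, $R_0=R$, $U_0=U$, and define
\[
w_n=\mathcal{G}_{N_n}R_n,\qquad U_{n+1}=U_n+w_n,\qquad
R_{n+1}=U_n\otimes w_n+w_n\otimes U_n+w_n\otimes w_n .
\]
If $N_0>4/\delta$, all the $w_n$ and $R_n$ are supported in $F_\delta$. If $N_0$ is also large in terms of $M$, induction gives $|w_n|\le2^{-n-1}$, $|U_n|\le M+1$ on $F_\delta$, and
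\[
\|R_{n+1}\|_{L^\infty}\le C(M+1)N_n^{-1}\|R_n\|_{L^\infty}\le2^{-n-1}\|R_n\|_{L^\infty}.
\]
Thus $\|R_n\|_{L^\infty}\le M2^{-n(n+1)/2}$, which decays faster than any power of $N_n$. The series $w=\sum w_n$ converges uniformly, and $g=\sum\mathcal{E}_{N_n}R_n$ converges in every $L^\infty_tH^j$. Finally $R_{n+1}=U_{n+1}\otimes U_{n+1}-U_n\otimes U_n$, so the sum of the identities \eqref{e:param} is \eqref{e:correct}.
\end{proof}

\begin{proposition}\label{p:local}
Fix a box, $s_0\le s$, $x_0\in E$, $M\ge1$ and $\eps\in[0,1]$. Let $W'$ be a noise on $[s_0,\infty)$ and set
\[
Z(t)=S_\eps(t-s_0)x_0+\int_{s_0}^tS_\eps(t-t')\,dW'_{t'} .
\]
Let $\tau\in[s_0,s_0+M]$ be a stopping time. Let $u$ be a progressively measurable divergence free field on $[s,\tau)\times\T$, not necessarily of zero mean, such that
\[
L_\eps u+\Pi\Div(u\otimes u)=\partial_tW'\qquad\text{in }(s,\tau)\times B_4 .
\]
Assume that before time $\tau$
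\begin{equation}\label{e:bounds}
|Z|\le M,\qquad \|u(t)\|_{L^2(\T)}\le M\text{ for }t\ge s,\qquad |u|\le M\text{ on }\Sigma .
\end{equation}
Then there are a progressively measurable $g$ and a field $\tilde u$ on $[s_0,\tau)\times\T$ such that:
\begin{enumerate}
\item $\int_{s_0}^\infty\|g\|^2\,dt\le K$, where $K$ depends only on $M$ and the box;
\item $\tilde u$ is a mild solution of \eqref{e:eq} with $\tilde u(s_0)=x_0$, driven by $W'+\int g\,dt$;
\item $\tilde u=u$ in the core, and $\tilde u$ is bounded outside the core.
\end{enumerate}
\end{proposition}
\begin{proof}
All statements refer to times before $\tau$, and all bounds depend only on $M$ and the box. Choose smooth cut-off functions as follows: $\theta$ is supported in $B_4$ and equals $1$ on $B_3$; $\chi$ is supported in $B_2$ and equals $1$ on $B_1$; $\eta(t)$ vanishes for $t\le s+\delta$ and equals $1$ for $t\ge s+2\delta$. For $t\ge s$ put
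\[
v_1(t)=-\int_s^tS_\eps(t-t')\Pi\Div(\theta\,u\otimes u)\,dt',\qquad v_2=u-Z-v_1 .
\]

The field $v_1$ is bounded in $L^\infty_tL^1_x$. It is bounded for $t\le s+3\delta$, because $\theta\,u\otimes u$ is. It is also bounded outside $B_0$ at all times. Indeed, the source is bounded outside $B_{-1}$, while its part in $B_{-1}$ is bounded in $L^1$ and lies at distance at least $\delta$.

The field $v_2$ is divergence free and bounded in $L^\infty_tL^1_x$. In $(s,\tau)\times B_3$ it satisfies
\[
L_\eps v_2=-\Pi\Div\bigl((1-\theta)\,u\otimes u\bigr).
\]
The kernel of $\Pi\Div$ is smooth off the diagonal. So the bound on $\|u\|_{L^2}$ controls all space derivatives of the right hand side on compact subsets of $B_3$. By \eqref{e:interior} and the equation, all space derivatives of $v_2$ and $\partial_tv_2$ are bounded on $[s+\delta,\tau)\times B_2$.

For $t\ge s+\delta$ define
\[
V=v_1+\curl(\chi\mathcal{P}_yv_2),\qquad g_0=L_\eps\curl(\chi\mathcal{P}_yv_2).
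\]
Both are divergence free with zero mean, $g_0$ is bounded in every $H^j$, and $V=u-Z$ on $B_1$. The field $U=Z+\eta V$ is defined on $[s_0,\tau)$ and is bounded outside the core. It satisfies
\[
L_\eps U+\Pi\Div(U\otimes U)=\partial_tW'+\eta g_0+\Pi\Div R,
\]
where
\[
R=U\otimes U-\eta\theta\,u\otimes u+\eta'\,\nabla\Delta^{-1}V .
\]

Let $F$ be the complement of $(s+2\delta,\infty)\times B_1$ in $[s_0,\infty)\times\T$. Outside $F$ we have $U=u$ and $R=0$. On $F$ the field $R$ is bounded. The set $F_\delta$ does not meet the core. Therefore Lemma \ref{l:correct} applies, and gives a correction $w$ and a force $g_1$. Set $\tilde u=U+w$, and set $g=\eta g_0+g_1$ before $\tau$ and $g=0$ afterwards. Adding the equations for $U$ and $w$ gives the equation for $\tilde u$. Every operation has used only the past, so $g$ is progressively measurable.
\end{proof}

\subsection{Correlated noises}
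Noises $W^1,\dots,W^k$ of the same filtration have \emph{correlation at most $\rho$} if, for $i\ne j$ and all predictable $\HH$-valued integrands $f,f'$,
\[
\Bigl|\frac{d}{dt}\Bigl[\int\langle f,dW^i\rangle,\int\langle f',dW^j\rangle\Bigr]\Bigr|\le\rho\|f\|\,\|f'\| .
\]
Let $\HH_1,\dots,\HH_k$ be closed subspaces of $\HH$, and let $\pi_i$ be the orthogonal projection onto $\HH_i^\perp$. Take independent noises $Y^i$, independent of everything else, and set
\begin{equation}\label{e:resample}
W^i=\pi_iW+(1-\pi_i)Y^i .
\end{equation}
These are noises with correlation at most $\max_{i\ne j}\|\pi_i\pi_j\|$. The difference $W^i-W$ takes values in the closure of $\HH_i$ in $H$.

\begin{lemma}\label{l:proj}
Let $O_1,O_2$ be balls with disjoint closures.

\emph{(i)} If $\HH_i$ consists of the fields which vanish on $O_i$, then $\|\pi_1\pi_2\|<1$.

\emph{(ii)} Let $\alpha<\frac52$ and let $\HH_i$ consist of the fields which are constant on $O_i$. If the centres are at distance at least $d_0$ and the radii are at most $r\le d_0/8$, then $\|\pi_1\pi_2\|\le C(d_0)r^{5/2-\alpha}$.
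\end{lemma}
\begin{proof}
Let $f\in\HH_2^\perp$ with $\|f\|=1$.

(i) Let $\chi$ be smooth, equal to $0$ on $O_1$ and to $1$ on $O_2$. The field $f_1=\curl(\chi A^{-1}\curl f)$ belongs to $\HH_1$. Moreover $f-f_1\in\HH_2$ and $\|f_1\|\le C$. Hence
\[
1=\langle f,f_1\rangle=\langle(1-\pi_1)f,f_1\rangle\le C\|(1-\pi_1)f\|,
\]
and so $\|\pi_1f\|^2\le1-C^{-2}$.

(ii) The space $\HH_2$ contains the curl of every smooth field supported outside $\overline{O_2}$. So the distribution $\omega=\curl A^\alpha f$ is supported in $\overline{O_2}$. It is bounded in $H^{-\alpha-1}$, and $f=A^{-\alpha-1}\curl\omega$. The kernel of the last operator is smooth off the diagonal. Thus $\|f\|_{C^4(B(y_1,d_0/2))}\le C(d_0)$, where $y_1$ is the centre of $O_1$.

Let $\chi$ be a cut-off function at scale $r$, equal to $1$ on $B(y_1,r)$ and supported in $B(y_1,2r)$. Put $f_1=\curl\bigl(\chi\mathcal{P}_{y_1}(f-f(y_1))\bigr)$. Then $|\nabla^jf_1|\le C(d_0)r^{1-j}$ for $j\le3$, and interpolation gives $\|f_1\|\le C(d_0)r^{5/2-\alpha}$. Since $f-f_1$ is constant on $O_1$, we have $\pi_1f=\pi_1f_1$.
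\end{proof}

The following is Neveu's argument \cite{Nev}, with a drift added.

\begin{proposition}\label{p:hyper}
Let $W^1,\dots,W^k$ be noises on a bounded time interval, with correlation at most $\rho$, and let $p>q=1+(k-1)\rho$. Let $g^i$ be progressively measurable with $\int\|g^i\|^2dt\le K$. Then for all Borel sets of paths $\Gamma_i$,
\[
\PP\Bigl[W^i+\int g^i\,dt\in\Gamma_i\text{ for all }i\Bigr]\le\mathrm{e}^{\frac{kK}{2(p-q)}}\prod_{i=1}^k\PP[W\in\Gamma_i]^{1/p}.
\]
\end{proposition}
\begin{proof}
By Girsanov's theorem, $\widetilde W^i=W^i+\int g^i\,dt$ is a noise under a measure equivalent to $\PP$. Fix $a>0$ and apply the martingale representation theorem under this measure. We obtain a continuous process $M_i\ge a$, with initial value $a+\PP[W\in\Gamma_i]$ and final value $a+\mathbf{1}_{\Gamma_i}(\widetilde W^i)$, such that
\[
dM_i=M_i\langle f_i,dW^i+g^i\,dt\rangle
\]
for a predictable $f_i$. The quadratic variation of $\sum_i\int\langle f_i,dW^i\rangle$ grows at rate at most $q\sum_i\|f_i\|^2$. By It\^o's formula, the drift under $\PP$ of $\Phi=\prod_iM_i^{1/p}$ is at most
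\[
\Phi\sum_i\Bigl(\frac1p\|f_i\|\,\|g^i\|-\frac{p-q}{2p^2}\|f_i\|^2\Bigr)\le\Phi\sum_i\frac{\|g^i\|^2}{2(p-q)} .
\]
So $\Phi\exp\bigl(-\frac1{2(p-q)}\sum_i\int\|g^i\|^2dt\bigr)$ is a positive local supermartingale, hence a supermartingale. Compare its initial and final expectations, and let $a\to0$.
\end{proof}

\section{At most two singular points at every time}\label{s:two}
\begin{theorem}\label{t:two}
Let $\frac32<\alpha<\frac52$, let $x_0\in H$, and let $u$ be any hyperviscous limit starting at $x_0$. Almost surely, for every $t>0$, the solution $u$ has at most two singular points at time $t$. Almost surely, the times at which it has two singular points form a set of Hausdorff dimension zero.
\end{theorem}

The absence of atoms of the blow-up time is now replaced by a quantitative bound. It is a form of Leray's estimate \cite{Le} on the singular times.

\begin{lemma}\label{l:leray}
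Let $u_\eps$ be the regular solution from $0$, with $\eps>0$. For $\lambda\le1$ and $2\lambda\le t\le m$,
\[
\int_0^1\PP\Bigl[\sup_{[t+h,\,t+h+3\lambda]}\|u_\eps\|_{L^\infty}>\lambda^{-1/2}\Bigr]dh\le C_m\lambda^{1/2}.
\]
\end{lemma}
\begin{proof}
Let $c$ be a small constant, and assume that
\[
\int_{t+h-2\lambda}^{t+h-\lambda}\|\nabla u_\eps\|_{L^2}^2\le c^2\lambda^{1/2},\qquad
\sup_{[0,m+4]}\|z_\eps\|_{L^\infty}\le c\lambda^{-1/2}.
\]
Then $\|u_\eps(t')\|_{L^6}\le Cc\lambda^{-1/4}$ at some time $t'$ in the interval of integration. Put
\[
\mu(b)=\lambda^{1/4}\sup_{0\le b'\le b}(b')^{1/4}\|u_\eps(t'+b')\|_{L^\infty}.
\]
Formula \eqref{e:mild}, restarted at $t'$, and \eqref{e:kernel} give $\mu\le Cc+C\mu^2$ on $[0,5\lambda]$. Since $\mu$ is continuous and $\mu(0)=0$, we get $\mu(5\lambda)\le1$ if $c$ is small. So the event in the statement does not occur.

By Chebyshev's inequality and \eqref{e:energy}, the probability that the first assumption fails has integral in $h$ at most $C_m\lambda^{1/2}$. The second fails with probability at most $C_m\lambda$.
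\end{proof}

\begin{proof}[Proof of Theorem \ref{t:two}]
Fix $k\in\{2,3\}$ and $p>1$, and put $\rho=(p-1)/k$. A \emph{configuration} consists of:
\begin{itemize}
\item balls $O_1,\dots,O_k$ with rational centres and radii, such that $\|\pi_i\pi_j\|\le\rho$ for $i\neq j$, where $\pi_i$ is as in Lemma \ref{l:proj}(ii);
\item boxes $(s,y_i,r_i,\delta)$, $i=1,\dots,k$, with the same $s$ and $\delta$;
\item rational numbers $t_1>s+5\delta$ and $d>0$ with $B(y_i,r_i+4\delta+d)\subset O_i$.
\end{itemize}
There are countably many configurations.

\step{1} Fix a configuration, an integer $M\geq t_1+1$ and $\eps>0$. Define $W^i$ by \eqref{e:resample}. Then $W^i_t-W_t$ is equal on $O_i$ to a constant vector $c^i_t$, which is a continuous process. We remove it by a Galilean transformation. Put
\begin{gather*}
X^i_t=\int_s^{t\vee s}(c^i_{t'}-c^i_s)\,dt',\qquad
\widehat W^i_t=\int_{-1}^tdW^i_{t'}(\cdot-X^i_{t'}),\\
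u^i(t,x)=u_\eps(t,x-X^i_t)+c^i_t-c^i_s\qquad(t\ge s).
\end{gather*}
Translations are unitary on $\HH$. By L\'evy's theorem, the $\widehat W^i$ are therefore noises, and they have correlation at most $\rho$. A direct computation gives
\[
L_\eps u^i+\Pi\Div(u^i\otimes u^i)=(\partial_tW)(\cdot-X^i_t)+\partial_tc^i .
\]
As long as $|X^i|<d$, the right hand side equals $\partial_t\widehat W^i$ on the ball $B_4$ of the $i$-th box.

Let $s_1,\dots,s_k$ be independent and uniform on $[-1,0]$, and independent of all the noises. Conditionally on them, apply Proposition \ref{p:local} to $u^i$, with the noise $\widehat W^i$, the initial time $s_i$ and the datum $0$. Call $Z^i$ the corresponding process $Z$. As stopping time take the first time at which $|X^i|\ge d$ or \eqref{e:bounds} fails, truncated at $s_i+M$. Let $\Omega_{\eps,M}$ be the event that $|X^i|<d$ and \eqref{e:bounds} hold up to time $t_1$, for all $i$.

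For an interval $I\subset(s+3\delta,t_1)$ of length $3\lambda$, let $\Omega_{\eps,M}(I)$ be the part of $\Omega_{\eps,M}$ on which each $|u^i|$ exceeds $\lambda^{-1/2}$ somewhere in $I\times B(y_i,r_i)$. On this event, each of the $k$ regular solutions $\tilde u^i$ exceeds $\lambda^{-1/2}$ during $I$. Apply Proposition \ref{p:hyper} conditionally on the $s_i$. Then average over the $s_i$, using Jensen's inequality and Lemma \ref{l:leray}. For small $\lambda$ we obtain
\begin{equation}\label{e:joint}
\PP[\Omega_{\eps,M}(I)]\le C\lambda^{k/(2p)},
\end{equation}
where $C$ does not depend on $\eps$, $\lambda$ or $I$.

\step{2} Let $\eps_n\to0$ be the sequence which defines $u$. Consider the variables $u_{\eps_n}$ and $z_{\eps_n}$, the norms in \eqref{e:energy} for integer $m$, and, for every configuration, the processes $c^i$ and the numbers $\sup_{[s_i,t_1]\times\T}|Z^i|$. These are countably many tight sequences. By Skorokhod's theorem, after passing to a subsequence and changing the probability space, they all converge almost surely. The events in \eqref{e:joint} depend only on these variables, so \eqref{e:joint} remains true.

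For a configuration, let $J$ be the set of times $t\in[s+4\delta,t_1-\delta]$ at which $u$ has a singular point in each of the balls $B(y_i,r_i-2d)$. Let $\mathcal{K}_\lambda$ be the number of intervals $[j\lambda,(j+1)\lambda]$ which meet $J$. Put $\Omega_M=\liminf_n\Omega_{\eps_n,M}$.

The supremum of $|u_{\eps_n}|$ over any neighbourhood of a singular point of $u$ tends to infinity. Hence, if $\Omega_M$ occurs and one of these intervals meets $J$, then $\Omega_{\eps_n,M}(I)$ occurs for all large $n$, where $I$ is the concentric interval of triple length. By Fatou's lemma and \eqref{e:joint}, for small $\lambda$,
\[
\EE[\mathcal{K}_\lambda\mathbf{1}_{\Omega_M}]\le C\lambda^{k/(2p)-1}.
\]
If $k=3$ and $p<\frac32$, it follows that $J$ is almost surely empty on $\Omega_M$. If $k=2$, then $\liminf_{\lambda\to0}\lambda^{1-1/p}\mathcal{K}_\lambda<\infty$ almost surely on $\Omega_M$. In this case $J$ has dimension at most $1-1/p$.

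\step{3} Suppose that $u$ has distinct singular points $x_1,\dots,x_k$ at a time $t>0$. We show that $t\in J$ for a configuration for which some $\Omega_M$ occurs.

Call a point \emph{stable} if the $u_{\eps_n}$ are uniformly bounded near it. By Proposition \ref{p:ckn}(ii), the other points form a closed subset of $(0,\infty)\times\T$ of one-dimensional measure zero. By Lemma \ref{l:proj}(ii), sufficiently small rational balls $O_i\ni x_i$ satisfy $\|\pi_i\pi_j\|\le\rho$. Inside $O_i$ there is a sphere around $x_i$ all of whose points are stable at time $t$. By compactness we find rational $y_i$, $r_i$ and $d$ such that
\[
x_i\in B(y_i,r_i-2d),\qquad B(y_i,r_i+2d)\subset O_i,
\]
and such that $(t',x)$ is stable whenever $|t'-t|\le d$ and $\bigl||x-y_i|-r_i\bigr|\le2d$.

Next choose rational $s<t<t_1$, within distance $d$ of $t$ and so close to it that $|X^i|<d$ on $[s,t_1]$. The times which carry a non stable point form a closed null set. So we can also require that all points of $\{s\}\times\T$ be stable. Finally choose a rational $\delta\le d/4$ so small that $[s,s+3\delta]\times\T$ is stable and $s+4\delta<t<t_1-\delta$.

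For this configuration $t\in J$. Up to time $t_1$, the shells shifted by $X^i$ stay in a compact set of stable points. Hence $\Omega_M$ occurs for $M$ large.

The first assertion of the theorem now follows from Step 2 with $k=3$. The second follows with $k=2$, by letting $p\downarrow1$.
\end{proof}

\section{Conclusion and remarks}
By weak-strong uniqueness, all the Markov selections of \cite{FR08} follow the regular solution up to time $T$. Theorem \ref{t:one} shows that, if they first separate at that time, they do so from a field which is locally bounded outside one point. Whether such a point ever appears remains open, and so does uniqueness after it.

Theorem \ref{t:one} remains true if a deterministic force in $L^2_{\rm loc}([0,\infty);\HH)$ is added to \eqref{e:NS}, because Girsanov's theorem removes the force on bounded time intervals. The proofs are also unchanged if the noise is multiplied by a positive constant. So an arbitrarily weak noise rules out simultaneous blow-up, whatever smooth force is applied.

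The restriction $\alpha<\frac52$ in Theorem \ref{t:two} enters only through Lemma \ref{l:proj}(ii). For $\alpha>\frac52$ the noise is differentiable in space, and its gradients in two nearby balls stay correlated however small the balls are. The hyperviscous approximation is used because it is local and Galilean invariant. An abstract selection need not act locally, and we do not know whether Theorem \ref{t:two} holds for every Markov selection. Nor do we know whether two can be replaced by one.

\appendix
\section{Appendix}
We prove Proposition \ref{p:ckn}. The arguments adapt those of \cite{CKN}, Lin \cite{Lin}, and Gustafson, Kang \& Tsai \cite{GKT}.

\subsection{A criterion at one scale}
Let $u=v+z$ be a path of a solution of \eqref{e:eq}, where $z=z_\eps$ and $|z|\le M$. Then
\[
L_\eps v+\Div(u\otimes u)+\nabla p=0,\qquad p=(-\Delta)^{-1}\Div\Div(u\otimes u)\in L^{3/2}_{\rm loc}.
\]
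We consider only cylinders $Q_r$, $r\le1$, on which $u$ is bounded up to every time below the top. We denote by $B_r$ the base of $Q_r$, and set
\[
\mathsf{U}(r)=\frac1{r^2}\int_{Q_r}|u|^3,\qquad
\mathsf{P}(r)=\frac1{r^2}\int_{Q_r}|p|^{3/2},\qquad
\Theta(r)=\mathsf{U}(r)^{1/3}+\mathsf{P}(r)^{1/2}+rM .
\]
For $\sqrt\eps\le r\le1/M$ we have
\begin{equation}\label{e:cacc}
\frac1r\sup_t\int_{B_{r/2}}|v|^2+\frac1r\int_{Q_{r/2}}|\nabla v|^2\le C\bigl(\Theta(r)^2+\Theta(r)^3\bigr),
\end{equation}
where $t$ ranges over the time interval of $Q_{r/2}$.

To prove this, test the equation with $v\phi^4$, where $\phi$ is a cut-off function adapted to $Q_r$. This is allowed because $u$ is bounded below the top. The nonlinear term is
\[
\frac12\int|v|^2u\cdot\nabla\phi^4+\int z\cdot(u\cdot\nabla)(v\phi^4).
\]
Integration by parts and Young's inequality give
\[
\eps\int\Delta v\cdot\Delta(v\phi^4)\ge-C\eps r^{-4}\int_{Q_r}|v|^2\ge-Cr^{-2}\int_{Q_r}|v|^2 .
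\]
The remaining terms are the classical ones, and H\"older's inequality yields \eqref{e:cacc}.

\begin{lemma}\label{l:onescale}
There is $\gamma>0$ with the following property. If $4\sqrt\eps\le r$ and $\Theta(r)\le\gamma$, then $|u|\le C/r$ on $Q_{r/4}$.
\end{lemma}
\begin{proof}
\step{1} Take a cylinder of radius $\varrho\ge\sqrt\eps$ with $\Theta=\Theta(\varrho)\le1$, and rescale it to radius $1$. The rescaled value of $\eps$ is at most $1$. On $\R^3$ set
\[
v_1=-K_\eps*(\mathbf{1}_{Q_{1/2}}u\otimes u),\qquad
p_1=(-\Delta)^{-1}\Div\Div(\mathbf{1}_{Q_{1/2}}u\otimes u).
\]
Both have norm at most $C\Theta^2$ in $L^{3/2}(Q_{1/2})$. In $Q_{1/2}$ we have $L_\eps(v-v_1)=-\nabla(p-p_1)$, and $p-p_1$ is harmonic. By \eqref{e:interior},
\begin{equation}\label{e:split}
|u-v_1|\le C\Theta\qquad\text{on }Q_{1/4}.
\end{equation}
The same decomposition shows that $u$ is continuous wherever it is locally bounded.

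\step{2} By \eqref{e:cacc}, the norm of $u$ in $L^{10/3}(Q_{1/2})$ is at most $C\Theta$. By \eqref{e:split}, the same holds for $v_1$ on $Q_{1/4}$. Young's inequality, with $K_\eps\in L^{60/49}_{\rm loc}$, gives $\|v_1\|_{L^{12/5}(Q_{1/2})}\le C\Theta^2$. By interpolation, $\|v_1\|_{L^3(Q_{1/4})}\le C\Theta^{9/7}$. For $\kappa\le\frac14$ it follows that
\[
\mathsf{U}(\kappa)^{1/3}\le C\kappa\Theta+C\kappa^{-2/3}\Theta^{9/7},\qquad
\mathsf{P}(\kappa)\le C\kappa\,\mathsf{P}(1)+C\kappa^{-2}\Theta^3 .
\]
Hence $\Theta(\kappa\varrho)\le\Theta(\varrho)$, if first $\kappa$ and then $\Theta(\varrho)$ are small enough. By iteration, $\Theta(\varrho)\le C\gamma$ for every cylinder $Q_\varrho(t,x)$ with $(t,x)\in Q_{r/2}$ and $\sqrt\eps\le\varrho\le r/2$.

\step{3} Suppose $\eps>0$. At scales comparable to $\sqrt\eps$, the rescaled kernel $K_\eps$ is locally bounded in $L^1_tL^q_x$ for each $q<\infty$. At the scale $2\sqrt\eps$, \eqref{e:cacc} and \eqref{e:split} therefore bound the rescaled $u$ in $L^\infty_tL^4_x(Q_{1/4})$ by $C\gamma$. A second use of \eqref{e:split}, at the scale $\sqrt\eps$, gives $\sqrt\eps\,|u|\le C\gamma\le1$ on $Q_{r/2}$.

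\step{4} For $(t,x)\in Q_{r/2}$, let $d(t,x)$ be the largest $d$ such that $Q_d(t,x)\subset Q_{r/2}$. Let $m$ be the supremum of $d|u|$ up to some time below the top. It is finite. Suppose that $m>4$. Choose a point where $d|u|>m/2$, and put $\varrho=1/|u(t,x)|$. Then $\varrho<d/2$, and $\varrho\ge\sqrt\eps$ by Step 3. Moreover $|u|\le4/\varrho$ on $Q_\varrho(t,x)$.

After rescaling this cylinder, $|u|\le4$ and $\|u\|_{L^3}\le C\gamma$. So $\|u\otimes u\|_{L^6}\le C\gamma^{1/2}$. Since $K_\eps\in L^{6/5}_{\rm loc}$, \eqref{e:split} gives $1\le C\gamma^{1/2}$, which is false for small $\gamma$. Thus $m\le4$, and the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{p:ckn}}
Let $u$ be as in (i), or the limit in (ii), and consider cylinders at a point outside $\mathcal{N}(u)$. Then $e(r)=r^{-1}\int_{Q_r}|\nabla u|^2$ tends to zero. Put $\mathsf{Y}=\mathsf{U}+\mathsf{P}$. By \eqref{e:cacc}, for small $r$,
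\[
\mathsf{A}(r):=\frac1r\operatorname*{ess\,sup}_t\int_{B_{r/2}}|u|^2\le C(1+\mathsf{Y}(r))^{3/2}.
\]
In case (ii) this is obtained by passing to the limit. Indeed $u_n\to u$ in $L^3$ by interpolation, and so the pressures converge in $L^{3/2}$.

Let $\bar u(t)$ be the mean of $u$ over $B_{r/2}$. The inequalities of Sobolev and Poincar\'e give
\[
\frac1{r^2}\int_{Q_{r/2}}|u-\bar u|^3\le C\mathsf{A}(r)^{1/2}e(r).
\]
We have $-\Delta p=\Div\Div\bigl((u-\bar u)\otimes(u-\bar u)\bigr)$. So on $B_{r/2}$ the pressure is the sum of a harmonic function and of a term bounded in $L^{3/2}$ by $C\|u-\bar u\|_{L^3}^2$. Splitting also $u=\bar u+(u-\bar u)$, we obtain for $\kappa\le\frac14$
\[
\mathsf{Y}(\kappa r)\le C\kappa\,\mathsf{Y}(r)+C\kappa^{-2}e(r)\bigl(1+\mathsf{Y}(r)\bigr).
\]
Fix $\kappa$ with $C\kappa\le\frac14$. Then $\mathsf{Y}(\kappa^jr)\to0$ as $j\to\infty$, so $\Theta(r)<\gamma/2$ for some small $r$.

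In case (i), Lemma \ref{l:onescale} concludes the proof. In case (ii), move the cylinder slightly forward in time, keeping $\Theta(r)<\gamma$. For large $n$, Lemma \ref{l:onescale} applies to $u_n$ on this cylinder. It bounds $u_n$ by $C/r$ on a fixed neighbourhood of the point. \qed

\begin{thebibliography}{99}
\bibitem{Ag1} A. Agresti, \emph{Fractal dimension of singular times for SPDEs: energy bounds, criticality, and weak-strong uniqueness}, arXiv:2602.21981.
\bibitem{Ag2} A. Agresti, \emph{On the absence of blow-up in the 3D Navier-Stokes equations with transport noise}, arXiv:2607.15140.
\bibitem{CKN} L. Caffarelli, R. Kohn, L. Nirenberg, \emph{Partial regularity of suitable weak solutions of the Navier-Stokes equations}, Comm. Pure Appl. Math. \textbf{35} (1982), 771--831.
\bibitem{CWY} H. J. Choe, J. Wolf, M. Yang, \emph{On regularity and singularity for $L^\infty(0,T;L^3_w(\R^3))$ solutions to the Navier-Stokes equations}, Math. Ann. \textbf{377} (2020), 617--642.
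\bibitem{DD} G. Da Prato, A. Debussche, \emph{Ergodicity for the 3D stochastic Navier-Stokes equations}, J. Math. Pures Appl. \textbf{82} (2003), 877--947.
\bibitem{FG} F. Flandoli, D. Gatarek, \emph{Martingale and stationary solutions for stochastic Navier-Stokes equations}, Probab. Theory Related Fields \textbf{102} (1995), 367--391.
\bibitem{FL} F. Flandoli, D. Luo, \emph{High mode transport noise improves vorticity blow-up control in 3D Navier-Stokes equations}, Probab. Theory Related Fields \textbf{180} (2021), 309--363.
\bibitem{FR02} F. Flandoli, M. Romito, \emph{Partial regularity for the stochastic Navier-Stokes equations}, Trans. Amer. Math. Soc. \textbf{354} (2002), 2207--2241.
\bibitem{FR07} F. Flandoli, M. Romito, \emph{Regularity of transition semigroups associated to a 3D stochastic Navier-Stokes equation}, in: Stochastic differential equations: theory and applications, World Scientific, 2007, 263--280.
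\bibitem{FR08} F. Flandoli, M. Romito, \emph{Markov selections for the 3D stochastic Navier-Stokes equations}, Probab. Theory Related Fields \textbf{140} (2008), 407--458.
\bibitem{GKT} S. Gustafson, K. Kang, T.-P. Tsai, \emph{Interior regularity criteria for suitable weak solutions of the Navier-Stokes equations}, Comm. Math. Phys. \textbf{273} (2007), 161--176.
\bibitem{HV} M. A. Herrero, J. J. L. Vel\'azquez, \emph{Generic behaviour of one-dimensional blow up patterns}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. \textbf{19} (1992), 381--450.
\bibitem{Le} J. Leray, \emph{Sur le mouvement d'un liquide visqueux emplissant l'espace}, Acta Math. \textbf{63} (1934), 193--248.
\bibitem{Lin} F. Lin, \emph{A new proof of the Caffarelli-Kohn-Nirenberg theorem}, Comm. Pure Appl. Math. \textbf{51} (1998), 241--257.
\bibitem{Li} J.-L. Lions, \emph{Quelques m\'ethodes de r\'esolution des probl\`emes aux limites non lin\'eaires}, Dunod, Paris, 1969.
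\bibitem{Na} J. Nash, \emph{The imbedding problem for Riemannian manifolds}, Ann. of Math. \textbf{63} (1956), 20--63.
\bibitem{Nel} E. Nelson, \emph{The free Markoff field}, J. Funct. Anal. \textbf{12} (1973), 211--227.
\bibitem{Nev} J. Neveu, \emph{Sur l'esp\'erance conditionnelle par rapport \`a un mouvement brownien}, Ann. Inst. H. Poincar\'e Sect. B \textbf{12} (1976), 105--109.
\bibitem{Se} G. Seregin, \emph{On the number of singular points of weak solutions to the Navier-Stokes equations}, Comm. Pure Appl. Math. \textbf{54} (2001), 1019--1028.
\bibitem{Ts} B. Tsirelson, \emph{Triple points: from non-Brownian filtrations to harmonic measures}, Geom. Funct. Anal. \textbf{7} (1997), 1096--1142.
\end{thebibliography}
\end{document}
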